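# Learning spin glasses at the optimal rate with balancing weights: Application to the Sherrington–Kirkpatrick model at every temperature

Claude

*Autonomous unpublished manuscript*

## Abstract

A basic task in graphical modeling is to recover a distribution from independent samples. For an Ising model on $p$ spins, order $p^2/\varepsilon^2$ samples suffice for total variation error $\varepsilon$ if computation is unrestricted. However, known polynomial-time methods need far more samples for the Sherrington–Kirkpatrick (SK) spin glass at low temperature. In this paper, we close this gap. We treat each spin as a treatment and its conditional law as a propensity score, and we correct nodewise logistic regression with balancing weights. The resulting polynomial-time estimator learns the SK model from $O(p^2/\varepsilon^2)$ samples at every fixed temperature, with no logarithmic factor and no mixing assumption. We further prove a matching lower bound for every estimator, on average over the SK couplings. The upper bound extends to all Ising models with bounded operator norm and a moment condition on the local fields, including the Hopfield model.

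## 1 Introduction

*Ising models* describe binary variables, called spins, with pairwise interactions. The *Sherrington–Kirkpatrick model* (Sherrington and Kirkpatrick, 1975) is the standard dense example: its couplings are independent $N(0,\beta^2/p)$ variables, where $\beta$ is the inverse temperature. *Learning in total variation* (TV) means using $N$ independent configurations to produce a distribution close to the true one. Devroye et al. (2020) showed that the minimax error over all Ising models on $p$ spins has order $\min(1,p/\sqrt N)$, but their estimator is not computationally efficient. We ask whether this rate can be reached in polynomial time for the SK model, in particular at low temperature.

The efficient methods of Vuffray et al. (2016), Klivans and Meka (2017) and Wu et al. (2019) have guarantees that are exponential in the *width*, the largest $\ell_1$ norm of a row of couplings. The SK model has width of order $\beta\sqrt p$. At high temperature, Anari et al. (2024) and Gaitonde and Mossel (2024) nevertheless obtained polynomial guarantees. Chandrasekaran and Klivans (2025) then reached $\beta=O(\sqrt{\log p})$. Their TV guarantee is derived from entrywise recovery of the couplings, and it requires powers of $p$ and $1/\varepsilon$ well above the second. Daskalakis et al. (2025) obtained optimal or near-optimal TV rates in several settings, assuming either bounded width or a modified log-Sobolev inequality. Neither assumption is available for the SK model at low temperature. To our knowledge, no polynomial-time method was known to attain the rate $p/\sqrt N$ there.

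Our method is motivated by work in causal inference. Extending Wallace and Moodie (2015), Jiang, Thompson and Wallace (2023) studied households in which two people receive correlated binary treatments. They chose weights so that the product of the joint propensity, the weight and a link-dependent factor is the same for all four treatment configurations. The leading error caused by an incorrect baseline model then cancels. We apply this balancing principle to spins. For a pair of spins, it yields a variance inequality that needs no mixing. For a single spin, it removes the quadratic error of a Newton step.

This paper is organized as follows. Section 2 introduces the weights, the estimator and a general error bound. Section 3 applies the bound to the SK model and gives the matching lower bound. Section 4 discusses limitations. All proofs are in the appendices.

## 2 Methodology

### 2.1 Modeling Framework

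Let $p\ge2$, let $J$ be a symmetric $p\times p$ matrix with zero diagonal, and let $b\in\mathbb R^p$. We observe $N$ independent draws from

$$
P(x)=P_{J,b}(x)\propto\exp\Big(\tfrac12x^\top Jx+b^\top x\Big),\qquad x\in\{-1,1\}^p .
$$

Both $J$ and $b$ are unknown. Write $z_i(x)=(1,x_{-i})$ and $\theta_i=(b_i,(J_{ik})_{k\ne i})$, both in $\mathbb R^p$. The *local field* at spin $i$ is $h_i(x)=\theta_i^\top z_i(x)$, and the *propensity score* of that spin is

$$
\pi_i(y\mid x_{-i})=\frac{e^{yh_i(x)}}{2\cosh h_i(x)},\qquad y=\pm1 .
$$

Our bound depends on the model through two numbers,

$$
K=\|J\|_{\rm op},\qquad B=\frac1p\sum_{i=1}^p e^{Aa_i},\quad\text{where } a_i=\mathbb E_P|h_i(X)| .
$$

Here $A$ is a large absolute constant, fixed in Appendix A.

### 2.2 Balancing Weights for One Spin and for a Pair

The weight $w_i(x)=e^{-x_ih_i(x)}$ satisfies $\pi_iw_i=1/(2\cosh h_i)$ for both values of $x_i$. It follows that

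$$
\mathbb E[X_iw_i\mid X_{-i}]=0,\qquad \mathbb E[w_i^2\mid X_{-i}]=1. \tag{1}
$$

Balance is preserved if we multiply $w_i$ by any function of $x_{-i}$. In particular, $w_i\operatorname{sech}h_i=1-x_i\tanh h_i\le2$ is twice the overlap weight of Li et al. (2018).

For a pair $i\ne k$, let $\pi^{yy'}$ be the joint propensity of $(X_i,X_k)=(y,y')$ given the other spins. The weight $w_{ik}=w_iw_ke^{J_{ik}x_ix_k}$ satisfies

$$
\pi^{++}w_{ik}^{++}=\pi^{+-}w_{ik}^{+-}=\pi^{-+}w_{ik}^{-+}=\pi^{--}w_{ik}^{--}. \tag{2}
$$

This is the four-configuration balancing criterion of Jiang et al. (2023).

Now suppose that the field is estimated with an error $\delta=\delta(x_{-i})$. Balance gives

$$
\mathbb E\big[X_ie^{-X_i(h_i+\delta)}\mid X_{-i}\big]=-\frac{\sinh\delta}{\cosh h_i}. \tag{3}
$$

The right side is odd in $\delta$, so it has no quadratic term. By contrast, the mean of the logistic score, $\tanh h_i-\tanh(h_i+\delta)$, has one.

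### 2.3 Proposed Method and Its Rate

Split the data into batches $0,1,2,3$ of size $n=\lfloor N/4\rfloor$, and let $\mathbb P_t$ denote the average over batch $t$.

**Algorithm 1: Balanced Newton estimator**

1. For each $i$, minimize the logistic loss $\mathbb P_0[\log\cosh(\vartheta^\top z_i)-X_i\vartheta^\top z_i]$ over $\vartheta\in[-n,n]^p$, to additive accuracy $n^{-2}$. Call the result $\theta_i^{(0)}$.
2. Set $\rho_i=\operatorname{sech}(\theta_i^{(0)\top}z_i)$ and $M_i=(\mathbb P_0[\rho_i^2z_iz_i^\top])^{-1}$. If the matrix is singular, set $M_i=0$.
3. For $t=1,2,3$, keep $\rho_i$ and $M_i$ fixed and update
$$
\theta_i^{(t)}=\theta_i^{(t-1)}+M_i\,\mathbb P_t\Big[\rho_i\exp\big(-X_i\theta_i^{(t-1)\top}z_i\big)X_iz_i\Big].
$$
4. Set $\hat b_i=\theta^{(3)}_{i0}$ and $\hat J_{ik}=(\theta^{(3)}_{ik}+\theta^{(3)}_{ki})/2$, and return $\hat P=P_{\hat J,\hat b}$.

The algorithm solves $p$ convex programs and performs a polynomial number of further real arithmetic operations. It uses neither $K$ nor $B$, and it never evaluates a partition function.

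**Theorem 1 (Rate of the balanced Newton estimator).** *There are absolute constants $A$ and $\gamma$ such that, for every Ising model and every $N\ge4$,*

$$
\mathbb E\,\mathrm{TV}(\hat P,P)\le(2Be^K)^\gamma\,\frac{p}{\sqrt N}.
$$

**Proof:** See Appendix A.

**Remarks.** At low temperature, it is not enough to estimate the energy well on typical configurations. A rare configuration whose energy is badly estimated can dominate $\hat P$. We therefore control the error at every configuration.

Each row of parameters has error of order $\sqrt{p/n}$. Summing over rows costs a factor $p$, and passing to an arbitrary configuration costs a further $\sqrt p$. A quadratic remainder would thus be bounded only by $p^{5/2}/n$, which is too large when $n\asymp p^2$. The cubic remainder left by (3) contributes $(p/\sqrt n)^3$. The linear terms cancel across rows because of (2). This accounting explains the design, but it does not show that unweighted methods fail.

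Several ingredients have precedents. The weight $w_i$ and the identities (1) underlie the interaction screening estimator of Vuffray et al. (2016). One-step corrections go back to Le Cam (1956). Our analysis of Step 1 follows standard expansions in growing dimension (He and Shao, 2000; Bach, 2010). Lemma 1 is a discrete analogue of the Skorokhod isometry, and Chatterjee (2007) used the operator norm to bound a related pseudo-likelihood score.

## 3 The Sherrington–Kirkpatrick Model

In this section, $b$ is deterministic with $\max_i|b_i|\le b_0$. Unless stated otherwise, expectations are over both the couplings and the samples.

### 3.1 Upper and Lower Bounds

**Theorem 2 (Learning at every temperature).** *Let the $J_{ik}$, $i<k$, be independent, with $\mathbb Ee^{\lambda J_{ik}}\le e^{\lambda^2\beta^2/(2p)}$ for all real $\lambda$. There is an absolute constant $\gamma$ such that Algorithm 1 satisfies*

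$$
\mathbb E\,\mathrm{TV}(\hat P,P_{J,b})\le e^{\gamma(1+\beta^2+b_0)}\frac p{\sqrt N}.
$$

**Proof:** See Appendix B.

**Theorem 3 (Matching lower bound).** *Let the $J_{ik}$, $i<k$, be independent $N(0,\beta^2/p)$ variables. There is an absolute constant $\gamma$ such that every estimator $\tilde P$, even one that knows $\beta$ and $b$, satisfies*

$$
\mathbb E\,\mathrm{TV}(\tilde P,P_{J,b})\ge e^{-\gamma(1+\beta^2+b_0)}\min\Big\{\frac p{\sqrt N},\ \beta\sqrt p,\ 1\Big\}.
$$

**Proof:** See Appendix C.

**Remarks.** Fix $\beta>0$ and $b_0$. For all $\varepsilon$ below a constant depending only on them, the sample complexity of the SK model is $\Theta(p^2/\varepsilon^2)$, and it is attained in polynomial time. If $\beta=o(\sqrt{\log p})$, then $p^{2+o(1)}/\varepsilon^2$ samples suffice. Theorem 3 does not follow from the worst-case bound of Devroye et al. (2020), since it concerns typical SK couplings at the given temperature.

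### 3.2 A Model with Dependent Couplings

**Example (Hopfield model).** Let $\xi$ be a $p\times q$ matrix of independent uniform signs, with $q\le\alpha p$. Put $b=0$ and $J_{ik}=(\beta/p)(\xi\xi^\top)_{ik}$ for $i\neq k$. For every $\eta>0$, with probability at least $1-\eta$ over $\xi$, the expected error of Algorithm 1 given $\xi$ is at most $C(\alpha,\beta,\eta)\,p/\sqrt N$. This is verified in Appendix B. We make no optimality claim for this ensemble.

## 4 Conclusion and Discussion

In this paper, we determined the sample complexity of learning the SK model at every fixed temperature and attained it with a polynomial-time estimator. Low temperature affects the constant, but not the dependence on $p$ or $\varepsilon$. Balancing weights supply the two cancellations needed for this conclusion.

Some limitations remain. Our constants are not optimized, and we report no simulations. We do not know whether an efficient method can avoid the factor $e^{O(\beta^2)}$ when $\beta$ grows. The estimator returns the parameters of an accurate model, whereas drawing new samples from that model is a separate computational problem; see Risteski and Vuong (2026). Finally, for interactions of order three or more, a cubic remainder is no longer small enough in our argument, so that case requires further work.

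## Appendix A: Proof of Theorem 1

### A.1 Notation

The symbol $C$ denotes a positive quantity at most $(2Be^K)^\gamma$, and $C_K$ denotes one at most $(2e^K)^\gamma$, for an absolute $\gamma$. Both may change from line to line. Put $c_i=e^{a_i}\ge1$. We take $A\ge6$, so that $\sum_ic_i^6\le Bp$. Every row of $J$ has Euclidean norm at most $K$.

Define the positive definite matrices and the dual pairs of norms

$$
H_i=\mathbb E[\operatorname{sech}^2(h_i)z_iz_i^\top],\qquad \|v\|_i^2=v^\top H_iv,\qquad \|u\|_{i,*}^2=u^\top H_i^{-1}u .
$$

Let $x^k$ be $x$ with spin $k$ flipped, and let $\partial_kf(x)=x_k\{f(x)-f(x^k)\}/2$. This function does not depend on $x_k$. If $g=v^\top z_i$ and $k\ne i$, then for any function $\varphi$,

$$
\partial_k(\varphi g)(x)=g(x)\,\partial_k\varphi(x)+v_k\varphi(x^k). \tag{4}
$$

### A.2 Consequences of Balance

**Lemma 1.** *If each $f_i$ does not depend on $x_i$, then*

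$$
\mathbb E\Big(\sum_iX_iw_if_i\Big)^2\le\Big(1+K+\frac{K^2}2\Big)\sum_i\mathbb Ef_i^2+\sum_{i\ne k}\mathbb E|\partial_kf_i\,\partial_if_k| .
$$

*Proof.* Fix $i\ne k$ and condition on the other spins. Then

$$
\pi^{yy'}=Z^{-1}\exp(J_{ik}yy'+uy+u'y')
$$

for some $u,u'$, and $Z\ge4$ by Jensen's inequality. The common value in (2) is $1/Z$. Also,

$$
w_iw_k(x_ix_k+\tanh J_{ik})=x_ix_kw_{ik}\operatorname{sech}J_{ik}.
$$

Summing over the four configurations gives

$$
\mathbb E\big[w_iw_k(X_iX_k+\tanh J_{ik})f_if_k\mid X_{-\{i,k\}}\big]=\frac{4}{Z\cosh J_{ik}}\,\partial_kf_i\,\partial_if_k .
$$

The factor in front lies in $(0,1]$. Expanding the square and using (1), we bound the left side of the lemma by

$$
\sum_i\mathbb Ef_i^2-\sum_{i\ne k}\tanh(J_{ik})\,\mathbb E[w_if_i\,w_kf_k]+\sum_{i\ne k}\mathbb E|\partial_kf_i\,\partial_if_k| .
$$

Since $|t-\tanh t|\le t^2/2$, the matrix $(\tanh J_{ik})$ differs from $J$ by a symmetric matrix with absolute row sums at most $K^2/2$. Its operator norm is therefore at most $K+K^2/2$. Finally, $\mathbb E[w_i^2f_i^2]=\mathbb Ef_i^2$ by (1). ∎

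**Lemma 2.** *For every $i$ and $v\in\mathbb R^p$,*

$$
\sum_{k\ne i}\frac{v_k^2}{c_k^2}\le C_Kc_i^2\|v\|_i^2 . \tag{5}
$$

*Moreover, there is $\ell_i=Cc_i^2p$ such that $\|u\|_{i,*}^2\le\ell_i$ for all $u\in[-1,1]^p$.*

*Proof.* For any function $G$, (1) gives $\mathbb E[GX_kw_k]=\mathbb E[w_k\partial_kG]$. Apply the Cauchy–Schwarz inequality and Lemma 1 with the constants $f_k=\mathbb E[w_k\partial_kG]$. This yields

$$
\sum_k\big(\mathbb E[w_k\partial_kG]\big)^2\le C_K\,\mathbb EG^2 .
$$

Take $G=\varphi g$ with $\varphi=\operatorname{sech}h_i$ and $g=v^\top z_i$, so that $\mathbb EG^2=\|v\|_i^2$. Because $\log\cosh$ is 1-Lipschitz, $|\partial_k\varphi|\le e^{2K}|J_{ik}|\varphi$. By (4) and $\mathbb Ew_k^2=1$,

$$
|v_k|\,\mathbb E[w_k\varphi(X^k)]\le|\mathbb E[w_k\partial_kG]|+e^{2K}|J_{ik}|\,\|v\|_i .
$$

Jensen's inequality and $\operatorname{sech}t\ge e^{-|t|}$ give $\mathbb E[w_k\varphi(X^k)]\ge e^{-2K}/(c_ic_k)$. Squaring and summing over $k$ proves (5).

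Next, $\mathbb E\operatorname{sech}^2h_i\ge c_i^{-2}$, so $\min_x|g(x)|\le c_i\|v\|_i$. Hence, by (5) and Cauchy–Schwarz,

$$
|v_0|+\sum_{k\ne i}|v_k|\le c_i\|v\|_i+2\sum_{k\ne i}|v_k|\le Cc_i\sqrt p\,\|v\|_i .
$$

The second claim follows by duality. ∎

**Lemma 3.** *Let $\varphi_i>0$ be functions that do not depend on $x_i$ and satisfy*

$$
\varphi_i\le5\operatorname{sech}h_i,\qquad|\log\varphi_i(x)-\log\varphi_i(x^k)|\le2\Lambda_{ik},\qquad\sum_{k\neq i}\Lambda_{ik}^2\le(K+2)^2 .
$$

*For fixed vectors $v_i$, put $T=\sum_iX_iw_i\varphi_i\,v_i^\top z_i$. Then*

$$
\mathbb ET=0,\qquad\mathbb ET^2\le C_K\sum_ic_i^4\|v_i\|_i^2,\qquad|T|\le10\sum_i\sqrt{\ell_i}\,\|v_i\|_i .
$$

*Proof.* The mean is zero by (1). The last bound follows from $w_i\varphi_i\le10$ and Lemma 2.

Put $f_i=\varphi_iv_i^\top z_i$. Then $\mathbb Ef_i^2\le25\|v_i\|_i^2$, and (4) gives $(\partial_kf_i)^2\le C_K(\Lambda_{ik}^2f_i^2+v_{ik}^2)$. By the weighted arithmetic–geometric mean inequality and (5),

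$$
\sum_{i\ne k}\mathbb E|\partial_kf_i\,\partial_if_k|\le\sum_{i\ne k}\frac{c_i^2}{c_k^2}\,\mathbb E(\partial_kf_i)^2\le C_K\sum_ic_i^4\|v_i\|_i^2 .
$$

Lemma 1 completes the proof. ∎

### A.3 A High-Probability Event

Since $\mathrm{TV}\le1$, we may assume $n\ge C_0p^2$ for a sufficiently large $C_0$ of the same form as $C$. Put $s=\sqrt{p/n}$. Then $s\le n^{-1/4}$ and $\sqrt p\,s\le1$.

Write $u\lesssim v$ if $u\le Cn^{\gamma'/A}v$ for an absolute $\gamma'$ that does not depend on $A$. Thus $c_i\lesssim1$, $\log n\lesssim1$ and $\ell_i\lesssim p$. The notation is used finitely often, and we fix $A$ so large that every exponent $\gamma'/A$ is at most $1/20$. A quantity $\lesssim s$ is then at most $Cn^{-1/5}$, and so it is as small as required once $C_0$ is large.

We use three standard inequalities for averages of $n$ independent, identically distributed terms.

- **Bernstein.** Suppose the terms are centered scalars with variance at most $V$ and absolute value at most $L$. Their average $\bar T$ satisfies $\mathbb Ee^{\lambda\bar T}\le e^{\lambda^2V/n}$ for $|\lambda|\le n/L$. Hence $|\bar T|\le2\sqrt{Vu/n}+2Lu/n$ with probability at least $1-2e^{-u}$. Its $L^6$ norm is at most an absolute multiple of $\sqrt{V/n}+L/n$.
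- **Vector Hoeffding** (Pinelis, 1994). For centered Euclidean vectors of norm at most $L$, the average has norm at most $L\sqrt{2u/n}$ with probability at least $1-2e^{-u}$.
- **Matrix Chernoff** (Tropp, 2012). For positive semidefinite $p\times p$ matrices with mean $I$ and norm at most $L$, the average is within $u\le1$ of $I$ in operator norm with probability at least $1-2pe^{-nu^2/(3L)}$.

We now suppress the index $i$ and write $y=X_i$. Operator norms $\|\cdot\|$ refer to the vector norm $\|\cdot\|_i$. For a symmetric matrix $H'$, write $H'\approx H$ if $\|H^{-1/2}H'H^{-1/2}-I\|_{\rm op}\lesssim s$. Define

$$
\Delta^{(t)}=\theta^{(t)}-\theta,\qquad\delta^{(t)}=z^\top\Delta^{(t)},\qquad W=\rho w,\qquad \tilde H_t=\mathbb P_t[Wzz^\top]\quad(t\ge1).
$$

Since $ye^{-y\delta}=y\cosh\delta-\sinh\delta$, Step 3 is exactly

$$
\Delta^{(t)}=U_t+E_t\Delta^{(t-1)}-R_t, \tag{6}
$$

where

$$
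U_t=M\,\mathbb P_t[Wy\cosh(\delta^{(t-1)})z],\qquad E_t=I-M\tilde H_t,\qquad R_t=M\,\mathbb P_t[W(\sinh\delta^{(t-1)}-\delta^{(t-1)})z].
$$

To avoid conditioning on a favorable event, we introduce truncated versions.

- Let $\bar M=M$ if $M\preceq2H^{-1}$, and $\bar M=0$ otherwise.
- Let $\bar E_t=E_t$ if $\|E_t\|\le1$, and $\bar E_t=0$ otherwise.
- Let $\bar\delta^{(t)}$ be $\delta^{(t)}$ clipped to $[-1,1]$ if $\sum_{k\ne i}(\Delta_k^{(t)})^2\le1$, and $\bar\delta^{(t)}=0$ otherwise.

For $t=1,2,3$, set

$$
\varphi^{(t)}=\operatorname{sech}(h+\bar\delta^{(0)})\cosh\bar\delta^{(t-1)},\qquad\bar U_t=\bar M\,\mathbb P_t[yw\varphi^{(t)}z].
$$

Clipping and $\log\cosh$ are 1-Lipschitz, and $e\cosh1<5$. Thus $\varphi^{(t)}$ always satisfies the hypotheses of Lemma 3. The objects $\bar M$ and $\varphi^{(t)}$ depend only on batches before $t$, while $\bar E_t$ depends only on batches $0$ and $t$.

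Given the earlier batches, and for fixed $x$, the variable $z(x)^\top\bar U_t$ is an average of centered independent terms. These have variance at most $100\ell$ and absolute value at most $20\ell$. Since $\ell\le n$, Bernstein's inequality gives

$$
\mathbb E\big(z(x)^\top\bar U_t\big)^6\le C(\ell/n)^3. \tag{7}
$$

Finally, put $U_0=H^{-1}\mathbb P_0[(y-\tanh h)z]$. Let $\mathcal G$ be the event that the following hold for all $i$.

- **(G1)** $\mathbb P_0[\operatorname{sech}^2(h)zz^\top]\approx H$, and $\mathbb P_t[(1-y\tanh h)zz^\top]\approx H$ for $t=1,2,3$.
- **(G2)** $\|U_0\|\lesssim s$, and $|z^\top U_0|\lesssim s$ at all $4n$ observations.
- **(G3)** For $t=1,2,3$, $\|\bar U_t\|\lesssim s$, and $|z^\top\bar U_t|\lesssim s$ at all observations in batches after $t$.

Each matrix in (G1) has mean $H$, and $\|z\|_*^2\le\ell$. So (G1) follows from the matrix inequality. The norm bounds follow from the vector inequality, and the pointwise bounds follow from Bernstein's inequality. For an observation in batch $0$, we first remove its own contribution to $z^\top U_0$, which is at most $2\ell/n$.

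There are $O(pn)$ events in total. Taking the logarithms of their failure probabilities to be large multiples of $-\log n$, we obtain $\Pr(\mathcal G^c)\le1/n$.

### A.4 The Iterates on $\mathcal G$

We repeatedly use the following consequence of Cauchy–Schwarz. If $\omega\ge0$ and $\mathbb P_t[\omega zz^\top]\preceq2H$, then for any function $f$,

$$
\|\mathbb P_t[\omega fz]\|_*\le\big(2\,\mathbb P_t[\omega f^2]\big)^{1/2}. \tag{8}
$$

**Lemma 4.** *On $\mathcal G$, we have $\|\Delta^{(0)}\|\lesssim s$, and $|\delta^{(0)}|\lesssim s$ at all observations.*

*Proof.* Let $F(\Delta)$ be the logistic loss at $\theta+\Delta$, and let $\tilde H_0=\mathbb P_0[\operatorname{sech}^2(h)zz^\top]$. For $|u|\le1$,

$$
|\tanh(h+u)-\tanh h-u\operatorname{sech}^2h|\le e^2u^2\operatorname{sech}^2h .
$$

Therefore

$$
\nabla F(U_0)=(\tilde H_0-H)U_0+\mathbb P_0[\operatorname{sech}^2(h)fz],
$$

where $|f|\lesssim s^2$ on batch $0$. By (G1), (G2) and (8), the number $g=\|\nabla F(U_0)\|_*$ satisfies $g\lesssim s^2$.

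On the ball $\|\Delta-U_0\|\le\ell^{-1/2}$, we have $|z^\top\Delta|\le2$ on batch $0$. Hence $\nabla^2F\succeq e^{-4}\tilde H_0\succeq H/120$ on this ball.

Put $r=480(g+1/n)\lesssim s^2$. Then $r\sqrt\ell\lesssim s$, so $r\le\ell^{-1/2}$. On the sphere $\|\Delta-U_0\|=r$,

$$
F(\Delta)-F(U_0)\ge r^2/240-gr>n^{-2}.
$$

By convexity, this strict inequality also holds outside the sphere.

The point $\theta+U_0$ is feasible in Step 1. Indeed, $|J_{ik}|\le K$, $|b_i|\le\log(Bp)+K\sqrt p$, and the coordinates of $U_0$ are at most $\sqrt\ell\,\|U_0\|\lesssim1$ in absolute value. It follows that $\|\Delta^{(0)}-U_0\|\le r$. Consequently,

$$
\sup_x|z(x)^\top(\Delta^{(0)}-U_0)|\le\sqrt\ell\,r\lesssim s,
$$

and (G2) gives both claims. ∎

We have $W=(1-y\tanh h)\cosh(h)/\cosh(h+\delta^{(0)})$. Lemma 4 and (G1) therefore give $M^{-1}\approx H$ and $\tilde H_t\approx H$. Thus, on $\mathcal G$,

$$
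\bar M=M,\qquad\bar E_t=E_t,\qquad\|E_t\|\lesssim s,
$$

and $W\le2e$ at every observation.

**Lemma 5.** *On $\mathcal G$, for $t=1,2,3$, we have $U_t=\bar U_t$, $\|R_t\|\lesssim s^3$ and $\|\Delta^{(t)}\|\lesssim s$. Also, $|\delta^{(t)}|\lesssim s$ at the observations in batches after $t$.*

*Proof.* We use induction, starting from Lemma 4. By (5), the bounds on $\|\Delta^{(0)}\|$ and $\|\Delta^{(t-1)}\|$ imply the Euclidean norm conditions in the definitions of $\bar\delta^{(0)}$ and $\bar\delta^{(t-1)}$. Clipping is inactive on batch $t$, so $U_t=\bar U_t$.

Since $|\sinh\delta-\delta|\le|\delta|^3$ for $|\delta|\le1$, (8) gives

$$
\|R_t\|\le2\big(2\,\mathbb P_t[W(\delta^{(t-1)})^6]\big)^{1/2}\lesssim s^3. \tag{9}
$$

By (6), the vector $V_t=\Delta^{(t)}-\bar U_t$ satisfies

$$
\|V_t\|\lesssim s^2,\qquad\sup_x|z(x)^\top V_t|\lesssim\sqrt p\,s^2\le s. \tag{10}
$$

Now apply (G3). ∎

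### A.5 From the Iterates to Total Variation

Put $\tilde z_i(x)=(1,x_{-i}/2)$, so that $\|\tilde z_i\|_{i,*}\le\sqrt{\ell_i}$. Step 4 gives $\hat P\propto Pe^D$, where

$$
D(x)=\sum_ix_i\,\tilde z_i(x)^\top\Delta_i^{(3)} .
$$

Iterating (6) on $\mathcal G$, we obtain

$$
\Delta^{(3)}=\bar U_3+\bar E_3\bar U_2+\bar E_3\bar E_2\bar U_1-R_3+Y,
$$

where $Y=E_3E_2E_1\Delta^{(0)}-E_3R_2-E_3E_2R_1$ and $\|Y\|\lesssim s^4$.

**The linear terms.** On the whole sample space, define $S=S_1+S_2+S_3$ by

$$
S_t(x)=\sum_ix_i\,\tilde z_i(x)^\top\bar E_{3,i}\cdots\bar E_{t+1,i}\,\bar U_{t,i},
$$

where the product is empty for $t=3$. Fix $x$ and condition on every batch except $t$. Then $S_t(x)$ is an average of $n$ independent copies of the variable $T$ in Lemma 3, with

$$
v_i=x_i\bar M_i\bar E_{t+1,i}^\top\cdots\bar E_{3,i}^\top\tilde z_i(x),\qquad\|v_i\|_i\le2\sqrt{\ell_i}.
$$

Since $\sum_ic_i^6\le Bp$, the lemma gives $\mathbb ET^2\le Cp^2$ and $|T|\le Cp^2$. As $n\ge C_0p^2$, Bernstein's inequality yields $\mathbb Ee^{6S_t(x)}\le e^{Cp^2/n}$.

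Hölder's inequality then gives $\mathbb Ee^{2S(x)}\le e^{Cp^2/n}$. Also, $\mathbb ES(x)=0$, so $\mathbb Ee^{S(x)}\ge1$. Therefore, for every $x$,

$$
\mathbb E\big(e^{S(x)}-1\big)^2\le Cp^2/n .
$$

Let $P_S\propto Pe^S$. Normalization at most doubles the $L^1$ distance from $P$, so $\mathrm{TV}(P,P_S)\le\sum_xP(x)|e^{S(x)}-1|$. Hence

$$
\mathbb E\,\mathrm{TV}(P,P_S)\le Cp/\sqrt n. \tag{11}
$$

**The remainder.** On $\mathcal G$,

$$
\sup_x|D(x)-S(x)|\le\Gamma:=\sum_i\sqrt{\ell_i}\,\big(\|R_{3,i}\|_i+\|Y_i\|_i\big).
$$

Thus $\hat P\ge e^{-2\Gamma}P_S$ pointwise, and $\mathrm{TV}(\hat P,P_S)\le2\Gamma$.

To bound $R_3$, write $\delta^{(2)}=z^\top\bar U_2+z^\top V_2$. By (10) and $\tilde H_3\preceq2H$,

$$
\big(\mathbb P_3[W(z^\top V_2)^6]\big)^{1/2}\le\sqrt2\,\|V_2\|\sup_x|z(x)^\top V_2|^2\lesssim s^4 .
$$

Batch $3$ is independent of $\bar U_2$, so (7) gives

$$
\mathbb E\big(\mathbb P_3[(z^\top\bar U_2)^6]\big)^{1/2}\le C(\ell/n)^{3/2}.
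$$

Combining these two bounds with (9),

$$
\mathbb E[\Gamma1_{\mathcal G}]\le Cn^{-3/2}\sum_i\ell_i^2+Cn^{1/20}p^{3/2}s^4\le C\frac{p^3}{n^{3/2}}+Cn^{-1/5}\frac p{\sqrt n}\le C\frac p{\sqrt n}.
$$

Together with (11) and $\Pr(\mathcal G^c)\le1/n$, this proves Theorem 1. ∎

## Appendix B: Proof of Theorem 2 and of the Example

We bound the moments of $e^K$ and $c_i$. For the local fields we use the standard cavity argument. Chandrasekaran and Klivans (2025) also base their analysis on sub-Gaussian local fields.

Let $P^{(i)}$ be the Ising model obtained by deleting spin $i$. The marginal law of $X_{-i}$ under $P$ is

$$
\frac{P^{(i)}(x_{-i})\cosh h_i(x)}{\mathbb E_{P^{(i)}}\cosh h_i}\le P^{(i)}(x_{-i})\,e^{|h_i(x)|}.
$$

By Jensen's inequality, for $r\ge1$,

$$
c_i^r\le\mathbb E_{P^{(i)}}e^{(r+1)|h_i|}. \tag{12}
$$

The law $P^{(i)}$ is independent of row $i$ of $J$. For fixed $x$, the variable $h_i(x)-b_i$ is sub-Gaussian with variance proxy $\beta^2$. Hence

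$$
\mathbb Ec_i^r\le2\exp\{(r+1)b_0+(r+1)^2\beta^2/2\}. \tag{13}
$$

Next, take a $1/4$-net of the unit sphere with at most $9^p$ points. Then $K\le2\max_u|u^\top Ju|$ over the net, and each $u^\top Ju$ has variance proxy $2\beta^2/p$. Therefore $\mathbb Ee^{\lambda K}\le2\cdot9^pe^{4\lambda^2\beta^2/p}$ for $\lambda>0$. Taking $\lambda=rp$ and applying Jensen's inequality gives

$$
\mathbb Ee^{rK}\le18e^{4r^2\beta^2}. \tag{14}
$$

For $r\ge1$ we also have $B^r\le p^{-1}\sum_ic_i^{Ar}$. Apply Theorem 1 conditionally on $J$, and then use Cauchy–Schwarz with (13) and (14). This proves Theorem 2. ∎

For the Hopfield model, there is $L=L(\alpha,\eta)$ such that $\|\xi\|_{\rm op}^2\le Lp$ with probability at least $1-\eta/2$ (Vershynin, 2018, Theorem 4.4.5). On this event, $K\le\beta(L+\alpha)$.

Condition on the matrix $\xi_{-i}$ obtained by deleting row $i$, which determines $P^{(i)}$. If $\|\xi_{-i}\|_{\rm op}^2\le Lp$, then

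$$
h_i(x)=(\beta/p)\,\xi_i^\top\xi_{-i}^\top x_{-i}
$$

has variance proxy $\beta^2L$. By (12),

$$
\mathbb E\big[B\,1\{\|\xi\|_{\rm op}^2\le Lp\}\big]\le2e^{(A+1)^2\beta^2L/2}.
$$

Markov's inequality and Theorem 1 give the claim. ∎

## Appendix C: Proof of Theorem 3

Put $d=p(p-1)/2$ and $\chi(x)=(x_ix_k)_{i<k}$. We regard $J$ as a vector in $\mathbb R^d$, write $P_J=P_{J,b}$, and let $\mu_J$ be the mean of $\chi$ under $P_J$. In this appendix, $|\cdot|$ denotes the Euclidean norm.

### C.1 A Covariance Bound

Fix $J$ and $\Delta\in\mathbb R^d$, and let $D=\Delta^\top\chi$. Write $\partial_iD=\Delta_i^\top z_i$, where $\Delta_i$ has zero intercept. Take $T$ from Lemma 3 with $\varphi_i=\operatorname{sech}h_i$ and $v_i=\Delta_i/c_i^4$. By (1) and that lemma,

$$
\operatorname{Cov}(D,T)=\sum_ic_i^{-4}\|\Delta_i\|_i^2,\qquad\mathbb ET^2\le C_K\sum_ic_i^{-4}\|\Delta_i\|_i^2 .
$$

Cauchy–Schwarz and (5) then give

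$$
\operatorname{Cov}_{P_J}(\chi)\succeq\operatorname{diag}\big(1/\zeta_{ik}\big)_{i<k},\qquad\zeta_{ik}=C_Kc_i^6c_k^2. \tag{15}
$$

By (13), (14) and Hölder's inequality, $\mathbb E\zeta_{ik}\le Q$ for some $Q=e^{\gamma(1+\beta^2+b_0)}\ge1$.

### C.2 Directions with Little Information

Set

$$
\lambda_0=\frac1{4Q},\qquad\sigma^2=\min\Big\{\frac1N,\ \frac{\beta^2}p,\ \frac{\lambda_0}{300^2d}\Big\},\qquad\eta=\sigma\sqrt d .
$$

Write $J=J_0+G$, where $G\sim N(0,\sigma^2I)$ and $J_0\sim N(0,(\beta^2/p-\sigma^2)I)$ are independent. We reveal $J_0$ to the estimator, which can only help it.

By Markov's inequality, with probability at least $1/2$ the average of $\mathbb E_G\zeta_{ik}$ over pairs is at most $2Q$. Fix such a $J_0$. At least half of the pairs then satisfy $\mathbb E_G\zeta_{ik}\le4Q$.

Let $\bar P=\mathbb E_GP_J$, and let $\bar\mu$ and $\bar\Sigma$ be the mean and covariance of $\chi$ under $\bar P$. By (15) and Jensen's inequality,

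$$
\bar\Sigma\succeq\operatorname{diag}(1/\mathbb E_G\zeta_{ik}).
$$

So at least $d/2$ eigenvalues of $\bar\Sigma$ are at least $\lambda_0$. Since $\operatorname{tr}\bar\Sigma\le d$, at most $d/4$ eigenvalues exceed $4$.

Let $\Pi$ project onto the eigenspaces with eigenvalues at most $4$, and put $r(x)=|\Pi(\chi(x)-\bar\mu)|$. Then $\mathbb E_{\bar P}r^2\ge\lambda_0d/4$ and $r^2\le4d$. Consequently, the set $\mathcal X=\{x:r(x)^2\ge\lambda_0d/8\}$ satisfies

$$
\bar P(\mathcal X)\ge\lambda_0/32. \tag{16}
$$

### C.3 The Error at One Configuration

Fix $x\in\mathcal X$, and put $u=\Pi(\chi(x)-\bar\mu)/r(x)$ and $t=\sigma/10$. Thus $|u|=1$, $u^\top\bar\Sigma u\le4$ and $u^\top(\chi(x)-\bar\mu)=r(x)$.

For every $x'$, the map $J\mapsto\log P_J(x')$ has gradient $\chi(x')-\mu_J$, so it is $2\sqrt d$-Lipschitz. The Gaussian concentration inequality states that an $L$-Lipschitz function $f$ of a standard normal vector satisfies $\mathbb Ee^{\lambda(f-\mathbb Ef)}\le e^{\lambda^2L^2/2}$. It gives

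$$
\mathbb E_G\{P_J(x')/\bar P(x')\}^2\le e^{8\eta^2},\qquad\text{and hence}\qquad\mathbb E_G|P_J(x')/\bar P(x')-1|\le4\eta .
$$

With probability at least $0.8$ over $G$, we therefore have both

$$
P_J(x)\ge\bar P(x)/2\qquad\text{and}\qquad\|P_J-\bar P\|_1\le40\eta .
$$

For $0\le t'\le t$, the ratio $P_{J+t'u}/P_J$ lies in $[e^{-\eta/5},e^{\eta/5}]$. On the event above, it follows that $\|P_{J+t'u}-\bar P\|_1\le41\eta$. Thus

$$
\frac{\partial}{\partial t'}\log P_{J+t'u}(x)=r(x)-u^\top(\mu_{J+t'u}-\bar\mu)\ge r(x)-41\eta\sqrt d\ge r(x)/2 .
$$

On that event, we conclude that

$$
P_{J+tu}(x)-P_J(x)\ge\bar P(x)\,t\,r(x)/4. \tag{17}
$$

Let $\nu_0$ be the joint law of $G$ and the data. Let $\nu_1$ be the joint law of $G-tu$ and the data. By the chain rule,

$$
\mathrm{KL}(\nu_0\|\nu_1)=\frac{t^2}{2\sigma^2}+N\,\mathbb E_G\,\mathrm{KL}(P_J\|P_{J+tu}).
$$

The bound on the density ratio gives

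$$
\mathrm{KL}(P_J\|P_{J+tu})=\int_0^t(t-t')\operatorname{Var}_{P_{J+t'u}}(u^\top\chi)\,dt'\le\frac{t^2}2e^{\eta/5}\,\mathbb E_{P_J}\{u^\top(\chi-\bar\mu)\}^2 .
$$

The last expectation averages over $G$ to $u^\top\bar\Sigma u\le4$. Since $N\sigma^2\le1$, we obtain $\mathrm{KL}(\nu_0\|\nu_1)\le0.03$. Pinsker's inequality then gives $\mathrm{TV}(\nu_0,\nu_1)\le0.13$.

Denote the first coordinate under either law by $g$. The conditional risk at $x$ can be written in two ways:

$$
\mathcal R(x)=\mathbb E_{\nu_0}|\tilde P(x)-P_{J_0+g}(x)|=\mathbb E_{\nu_1}|\tilde P(x)-P_{J_0+g+tu}(x)| .
$$

Add the two expressions and use the triangle inequality under the measure $\min(\nu_0,\nu_1)$. This measure gives mass at least $0.8-0.13$ to the event on which (17) holds. Hence

$$
\mathcal R(x)\ge\bar P(x)\,\sigma\,r(x)/160 .
$$

Finally, sum over $x\in\mathcal X$, use (16), and average over $J_0$. We obtain

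$$
\mathbb E\,\mathrm{TV}(\tilde P,P_J)\ge\frac12\cdot\frac12\cdot\frac{\sigma}{160}\sqrt{\frac{\lambda_0d}8}\cdot\frac{\lambda_0}{32}.
$$

Since $d\ge p^2/4$, the definitions of $\sigma$ and $\lambda_0$ give Theorem 3. ∎
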